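\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\title{\bf Stabilisation of heterodimensional cycles of arbitrary co-index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract.}
We consider non-degenerate heterodimensional cycles of any co-index $k$ that have at least seven non-transverse connecting orbits. We prove that such a cycle can be locally stabilised by a $C^r$-small perturbation ($r=1,\dots,\infty$) if and only if its $k$ central directions split into at most two dominated blocks. With one block, the perturbation creates a blender with dimension jump $k$. We deduce that, for a $C^1$-generic diffeomorphism, two saddles of a homoclinic class are involved in a robust cycle whenever the class has at most one dominated splitting strictly between their indices. In particular, this always holds when the indices differ by two. For every larger difference we give a locally generic counterexample.

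\section{Main results}\label{sec:main}

Two hyperbolic sets form a heterodimensional cycle if the unstable manifold of each meets the stable manifold of the other, while their indices (the dimensions of the unstable bundles) are different. The difference $k$ of the indices is the co-index. A cycle between periodic orbits is destroyed by a generic perturbation. A cycle between basic sets (transitive, locally maximal hyperbolic sets) can be $C^r$-robust, i.e., persist for the continuations of these sets under all $C^r$-small perturbations. We write ``robust'' for ``$C^1$-robust''. The first example is due to Abraham and Smale \cite{AS}, and a general mechanism, the blender, was found by Bonatti and D\'iaz \cite{BD96}.

The case $k=1$ is well understood. Every cycle of co-index one is approximated by robust ones, as was shown by Bonatti and D\'iaz in $C^1$ \cite{BD08} and by Li and Turaev in $C^r$ \cite{LT24}. The cycle is said to be stabilised if the new basic sets contain the original saddles. This is not always possible \cite{BD12}, but it is possible in $C^1$ as soon as the non-transverse intersection contains two orbits \cite[Corollary 1]{BDK}. The local $C^r$-stabilisation problem is solved in \cite{LT24}.

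Much less is known for $k\geq2$. Robust cycles of any co-index exist in specially constructed skew products \cite{BKR}. In a $C^1$-generic homoclinic class, saddles of different indices are joined by a chain of robust cycles of co-index one \cite{BCDG}. The strongest bifurcation result known to us is due to Barrientos, D\'iaz, Ki, Lizana and P\'erez \cite{BDKLP}. They proved that certain partially hyperbolic cycles of co-index two, called non-escaping, are $C^1$-approximated by robust cycles of co-index two, and left higher regularity and stabilisation open. They asked whether, for any $k$, some ``simple'' class of cycles, defined by conditions on saddles and on the intersections of their invariant manifolds, generates robust cycles of co-index $k$. They also asked whether such a class can generate blenders with any given dimension jump \cite[Questions 2 and 3]{BDKLP}.

We answer both questions positively, in every $C^r$ and with stabilisation, and we find an obstruction which cannot be seen for $k\leq2$. The starting point is an idea of Li and Turaev \cite{LT20}, who obtained a heterodimensional cycle from two homoclinic tangencies in a situation where one tangency is not enough. They split the first tangency to create a periodic orbit whose multipliers are controlled through the trace and the determinant of the return map. They then split the second one independently, so as to hit the strong-stable leaf of this orbit. We divide the work in the same way among the non-transverse orbits of a heterodimensional cycle.

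Let $M$ be a closed $d$-dimensional manifold and $f\in\Diff^r(M)$, $r=1,\dots,\infty$. Let $P$ and $Q$ be hyperbolic periodic points of indices $u\geq1$ and $u+k$, where $k\geq 1$ and $s=d-u-k\geq1$. We consider a \emph{cycle} $\C$ which consists of
\begin{itemize}
\item distinct periodic orbits $O_0=Q,\,O_1,\dots,O_p=P$, where $O_1,\dots,O_p$ are saddles of index $u$;
\item an orbit $\Gamma_l\subset W^u(O_{l-1})\cap W^s(O_l)$ for each $l=1,\dots,p$;
\item finitely many orbits $F_1,F_2,\ldots\subset W^u(P)\cap W^s(Q)$, called \emph{fragile}.
\end{itemize}
The main case is $p=1$; the additional saddles are needed only for Theorem \ref{thm3}. The cycle is \emph{locally $C^r$-stabilisable} if, for every neighbourhood $U$ of $\C$, there are diffeomorphisms arbitrarily $C^r$-close to $f$ with a robust cycle between basic sets $\Lambda_1,\Lambda_2\subset U$ that contain the continuations of $P$ and $Q$, respectively. We assume the following.

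\smallskip
(C1) The multipliers of each $O_l$ are simple, and two of them have the same modulus only if they are complex conjugate.
\smallskip

Order the multipliers so that $|\lambda_{l,1}|\geq\dots\geq|\lambda_{l,d}|$. We say that $O_l$ has a \emph{focus at $j$} if $\lambda_{l,j}$ and $\lambda_{l,j+1}$ are complex conjugate. An integer $j$ with $u<j<u+k$ is a \emph{gap} if none of the saddles has a focus at $j$.

A basic set of index $i$ is a \emph{cs-blender with jump $a$} if there is a non-empty $C^1$-open set of $(d-i-a)$-dimensional discs, each of which meets the unstable set of the continuation of the basic set for all $C^1$-close maps. A cu-blender is a cs-blender of the inverse map.

\begin{thm}\label{thm1}
Let $\C$ satisfy (C1) and have at least seven fragile orbits. If there is at most one gap, then $\C$ is locally $C^r$-stabilisable. If the gap is $u+a$, then $\Lambda_1$ contains a cs-blender with jump $a$, and $\Lambda_2$ contains a cu-blender with jump $k-a$. If there is no gap, then four fragile orbits suffice, $\Lambda_1$ contains a cs-blender with jump $k$, and $\Lambda_2$ is the orbit of $Q$. If $f$ is $C^\infty$, the perturbed map can be taken $C^\infty$ and equal to $f$ outside $U$.
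\end{thm}

No partial hyperbolicity is assumed. The condition on the gaps always holds when $k\leq2$. For any $k$ it holds on an open set of multipliers, for example when $P$ has foci at $u+1,u+3,\dots$ and $Q$ has foci at $u+2,u+4,\dots$. The condition on the fragile orbits is automatic for the time-one map of a flow with a heteroclinic cycle between two equilibria. We do not claim that the number seven is optimal, although it cannot be replaced by one \cite{BD12}. In particular, Theorem \ref{thm1} does not include the theorem of \cite{BDKLP}, which allows a single fragile orbit.

The condition on the gaps is necessary. We say that an invariant set is \emph{dominated at $j$} if it has a dominated splitting whose more expanded bundle has dimension $j$. Consider the following non-degeneracy condition.

\smallskip
(C2) The set $\C$ is dominated at every gap.
\smallskip

This is a transversality condition along each heteroclinic orbit, and it can be achieved by a small perturbation that keeps the cycle.

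\begin{thm}\label{thm2}
Let $\C$ satisfy (C1) and (C2) and have at least two gaps. Then there is a neighbourhood $U$ of $\C$ such that no $C^r$-diffeomorphism sufficiently $C^1$-close to $f$ has a $C^r$-robust cycle between basic sets in $U$ of indices $u$ and $u+k$.
\end{thm}

We outline the proofs. The gaps divide the central directions into one or two blocks. For each block we use one fragile orbit to create a periodic orbit whose multipliers in this block are roots of unity. The arguments of the foci serve as parameters here, as in \cite{GST} (see also \cite{BDP}). The other fragile orbits connect the strong invariant manifolds of the new orbits to themselves, to each other, and to $P$ and $Q$. We then unfold the homoclinic connections into blenders. With one central direction and in $C^1$, this is the approach of \cite{BD08}. The blenders are detected by a covering property, as in \cite{NP,BKR}, after a rescaling similar to that in \cite{LT24}. The idea of sharing the missing dimensions between two blenders is due to Asaoka \cite{As} and is also used in \cite{BDKLP}. Theorem \ref{thm2} follows from a count of box dimensions in the spirit of \cite{PT}: near $\C$ there is so little entropy that each basic set can fill only one block.

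Theorem \ref{thm1} has the following consequence for generic dynamics.

\begin{thm}\label{thm3}
For every $f$ in a residual subset of $\Diff^1(M)$ the following holds. Let $P$ and $Q$ be saddles of indices $u<u+k$ in the same homoclinic class, and let this class be dominated at no more than one $j$ with $u<j<u+k$. Then $P$ and $Q$ belong to transitive hyperbolic sets that form a robust cycle. In particular, this is always the case when $k=2$.
\end{thm}

The last statement fails for all larger $k$, even if the basic sets may lie anywhere in the manifold.

\begin{thm}\label{thm4}
For every $k\geq3$ there is a $C^\infty$-diffeomorphism of $\mathbb S^2\times\mathbb S^k$ which has a cycle of co-index $k$ between fixed points $P$ and $Q$, with infinitely many fragile orbits, and a $C^1$-neighbourhood $\mathcal U$ where no map has a robust cycle of co-index three or more. Moreover, the continuations of $P$ and $Q$ lie in the same homoclinic class for generic maps in a non-empty open subset of $\mathcal U$.
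\end{thm}

In Section \ref{sec:return} we construct periodic orbits near the cycle. In Section \ref{sec:neutral} we adjust their multipliers and connect their invariant manifolds. Blenders are found in Section \ref{sec:blenders}, and the dimension estimate is given in Section \ref{sec:dim}. The theorems are proved in Section \ref{sec:proofs}.

\section{The first return map}\label{sec:return}

In Sections \ref{sec:return}--\ref{sec:blenders} we work under the assumptions of Theorem \ref{thm1}. Its conclusion is $C^1$-open, so the final map can be smoothed and we may take $r$ finite. Apart from an initial smoothing of $f$, all perturbations are supported in $U$.

We use one elementary perturbation repeatedly. Fix a small ball around a point $z$. For $z',z''$ close to $z$, choose a diffeomorphism $h$ which is supported in the ball, is a translation near $z$, and takes $z'$ to $z''$. We can do this so that $h\to id$ in $C^\infty$ as $z',z''\to z$. If the backward $g$-orbit of $z'$ and the forward $g$-orbit of $z''$ do not return to the ball, then $h\circ g$ joins them into one orbit. Orbits that avoid the ball are unchanged. Finite orbit segments are joined in the same way. We call this \emph{gluing at $z$}.

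Each heteroclinic point is isolated in $\C$, and local invariant manifolds depend continuously on the map. Hence gluing restores the heteroclinic orbits of $\C$ after any small perturbation. We may therefore assume, without changing the gaps, that $f$ is $C^\infty$, that the arguments of all $\lambda_{l,j}$ are rational multiples of $\pi$, and that for each $l$ the distinct numbers among the $\ln|\lambda_{l,j}|$ are rationally independent.

There are then no resonances. By Sternberg's theorem \cite{St}, the period map near $O_l$ is a linear map $L_l$ in some $C^\infty$ coordinates. We take $L_l$ in real Jordan form, with the $j$-th basis vector $v_j$ corresponding to $\lambda_{l,j}$. Fix $N_0$ such that all $L_l^{N_0}$ are diagonal with positive entries.

If there is a gap $u+a$, define two \emph{blocks} $I_1=\{u+1,\dots,u+a\}$ and $I_2=\{u+a+1,\dots,u+k\}$. Otherwise there is only the block $I_1$, with $a=k$. To the block $I_\nu$ we assign the fragile orbit $F_\nu$. We often omit $\nu$ from the notation.

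Choose points $M^-_{l-1}\in W^u_{loc}(O_{l-1})$ and $M^+_l\in W^s_{loc}(O_l)$ on $\Gamma_l$, and points $M^-_p\in W^u_{loc}(P)$ and $M_0^+\in W^s_{loc}(Q)$ on $F_\nu$. Let $G_l$ be the iterate of the map that takes a neighbourhood of $M^-_{l-1}$ to a neighbourhood of $M^+_l$, where $M^-_{-1}=M^-_p$, and let $A_l$ be its derivative at $M^-_{l-1}$. The matrices $A_l$ can be perturbed freely and independently without moving the orbits. So we may impose finitely many open and dense conditions on them. The first one is that the intersections along the $\Gamma_l$ are transverse.

Let $n\to\infty$ through multiples of $N_0$. For each block choose a multiple $m=m_\nu(n)$ of $N_0$ such that, with
\begin{equation}\label{eq:sigma}
\sigma_j=|\lambda_{0,j}|^{m}\prod_{l=1}^p|\lambda_{l,j}|^{n},
\end{equation}
the product $K=\prod_{j\in I_\nu}\sigma_j$ stays bounded away from $0$ and $\infty$. This is possible, and $m\to\infty$, because $|\lambda_{0,j}|>1>|\lambda_{l,j}|$ for $j\in I_\nu$ and $l\geq1$. Put $n_0=m$ and $n_l=n$ for $l\geq1$.

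We now introduce $k$ parameters.
\begin{itemize}
\item For each $j$ with $j,j+1\in I_\nu$, choose one saddle $O_l$ with a focus at $j$, and increase the rotation angle of this focus by $\alpha_j/n_l$, where $\alpha_j\in[0,\pi]$.
\item Multiply the first $u+a$ multipliers of $P$ by $e^{\tau_1/n}$ and the others by $e^{\tau_2/n}$, where $|\tau_\nu|\leq\tau^*$ for a large constant $\tau^*$. If there is one block, multiply all of them by $e^{\tau_1/n}$.
\end{itemize}
Denote the vector of parameters by $\eps$. With fixed cut-off functions we obtain a family $f_\eps$ which tends to $f$ in $C^\infty$ as $n\to\infty$. Its period maps, still denoted by $L_l$, are linear in fixed smaller neighbourhoods of the saddles, and we take the points $M_l^\pm$ in these neighbourhoods. All limits below are uniform in $\eps$.

\begin{lem}\label{lem:close}
For large $n$, a gluing at $M_0^+\in F_\nu$, which is continuous in $\eps$ and tends to the identity, creates a periodic orbit $S_\nu$ that passes $o(1)$-close to all the points $M_l^\pm$. The derivative of its first return map is continuous in $\eps$ and has the form
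\begin{equation}\label{eq:M}
\mathcal M=A_0'L_p^{n}A_p'\cdots L_1^{n}A_1'L_0^{m},\qquad A_l'=A_l+o(1).
\end{equation}
\end{lem}

\begin{proof}
Superscripts $u,s$ denote the unstable and stable coordinates in each chart. We look for points $x_l$ near $M_l^-$ and $y_l$ near $M_l^+$ such that $y_{l+1}=G_{l+1}(x_l)$ for $l<p$ and
\[
y_l^u=L_l^{-n_l}x_l^u,\qquad x_l^s=L_l^{n_l}y_l^s\qquad(l=0,\dots,p).
\]
We prescribe $y_0^s=(M_0^+)^s$ and $x_p^u=(M_p^-)^u$. Two of the displayed equations define $y_0^u$ and $x_p^s$. The others form a system for $x_0,\dots,x_{p-1}$ whose right-hand sides tend to zero in $C^1$. In the limit it says that $x_l\in W^u_{loc}(O_l)$ and $G_{l+1}(x_l)\in W^s_{loc}(O_{l+1})$. By transversality, $x_l=M_l^-$ is a non-degenerate solution of the limit system once $k$ suitable affine constraints are imposed on $x_0$.

The implicit function theorem gives an orbit segment from $y_0$ to $G_0(x_p)$ which is continuous in $\eps$. Both ends tend to $M_0^+$, and we glue them. The segments for the two blocks follow different fragile orbits, so the two gluings do not interfere.
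\end{proof}

\section{Neutral periodic orbits and their connections}\label{sec:neutral}

We call a periodic orbit $S$ \emph{neutral of type $(i,a)$} if it has $i$ multipliers outside the unit circle, $d-i-a$ inside, and $a$ simple multipliers that are $2a$-th roots of unity. We denote its strong-unstable and strong-stable manifolds, of dimensions $i$ and $d-i-a$, by $W^+(S)$ and $W^-(S)$.

\begin{lem}\label{lem:neutral}
For every large $n$ there is $\eps$ such that $S_1$ is neutral of type $(u,a)$ and, if there are two blocks, $S_2$ is neutral of type $(u+a,k-a)$.
\end{lem}

\begin{proof}
In this proof we write either block as $\{i+1,\dots,i+a\}$. Let
\[
\det(I+z\mathcal M)=\sum_{j=0}^d e_jz^j,\qquad e_j=\tr\wedge^j\mathcal M,\qquad w_j=\sigma_1\cdots\sigma_j,
\]
where \eqref{eq:sigma} is now evaluated for $f_\eps$. The matrices $L_l$ are normal, so $e_j=O(w_j)$.

The sequence $\sigma_j$ is non-increasing and $w_{i+a}/w_i=Ke^{a\tau_\nu}$. Both $\sigma_i/\sigma_{i+1}$ and $\sigma_{i+a}/\sigma_{i+a+1}$ tend to infinity, since the moduli of the multipliers drop strictly at $u$ for $P$, at $u+k$ for $Q$, and at a gap for every saddle. Hence $\sigma_i\to\infty$ and $\sigma_{i+a+1}\to0$, and
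\begin{equation}\label{eq:w}
w_j=o(w_i)\ \text{ for } j\notin[i,i+a],\qquad w_i=O(w_j)\ \text{ for } j\in[i,i+a].
\end{equation}

Let $j\in[i,i+a]$. The operator $\wedge^jL_l^{n_l}$, divided by its norm, converges to an operator $\Pi_{l}$. If $O_l$ has no focus at $j$, then $\Pi_l$ is the coordinate projection onto the line of $v_1\wedge\dots\wedge v_j$. Otherwise it is the coordinate projection onto the plane $v_1\wedge\dots\wedge v_{j-1}\wedge\mathrm{span}(v_j,v_{j+1})$, followed by the rotation by $\alpha_j$ if this focus carries a parameter. By \eqref{eq:M},
\[
e_j=w_j(c_j+o(1)),\qquad c_j=\tr\big(\wedge^jA_0\,\Pi_p\wedge^j\!A_p\cdots\Pi_1\wedge^j\!A_1\,\Pi_0\big).
\]
The numbers $c_i$ and $c_{i+a}$ do not depend on $\eps$. For $i<j<i+a$, the number $c_j$ depends only on $\alpha_j$, and $c_j(\pi)=-c_j(0)$. At $\eps=0$ each $c_j$ is a polynomial in the entries of the $A_l$, and it equals $1$ or $2$ when all $A_l=I$. We may therefore assume that all these values are non-zero.

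Let $\omega$ be the sign of $c_ic_{i+a}$. The polynomial $\det(I+z\mathcal M)$ is divisible by $1+\omega z^a$ exactly when
\[
\sum_{q\in\mathbb Z}(-\omega)^qe_{j+qa}=0\qquad(j=i,\dots,i+a-1),
\]
where $e_j=0$ for $j\notin[0,d]$. By \eqref{eq:w}, after division by $\pm w_j$ these equations become
\[
|c_i|-Ke^{a\tau_\nu}|c_{i+a}|+o(1)=0,\qquad c_j(\alpha_j)+o(1)=0\quad(i<j<i+a).
\]
All blocks together give $k$ continuous equations on the $k$-dimensional box of parameters. For large $\tau^*$ and $n$, each left-hand side has opposite signs on the two faces corresponding to its own parameter. The Poincar\'e--Miranda theorem gives a solution.

At this solution $e_j=o(w_i)$ for all $j\neq i,i+a$. Hence the coefficients of $e_i^{-1}\det(I+z\mathcal M)$ tend to those of $z^i(1+\omega z^a)$. Besides the $a$ roots of $1+\omega z^a$, there are therefore $i$ roots that tend to zero and $d-i-a$ that tend to infinity. The multipliers are the numbers $-1/z$, where $z$ is a root.
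\end{proof}

We take $\eps$ from Lemma \ref{lem:neutral}. By an arbitrarily small change of $G_0$ which keeps $S_\nu$ and its neutral multipliers, we also make the distinct logarithms of the moduli of its other multipliers rationally independent.

\begin{lem}\label{lem:discs}
Let $V$ be a neighbourhood of the union of the saddles, the orbits $\Gamma_l$ and $F_\nu$. For large $n$, the manifold $W^+(S_\nu)$ contains a disc near $M_p^+$ which is a Lipschitz graph over a neighbourhood of zero in the unstable coordinates of $P$, and whose backward orbit lies in $V$. The same holds for $W^-(S_\nu)$, the point $M_0^-$, the stable coordinates of $Q$ and the forward orbit.
\end{lem}

\begin{proof}
No parameter is attached to a focus at $u$, so $L_l^{n_l}=\mathrm{diag}(L',L'')$ with respect to $\R^u\times\R^{d-u}$. Moreover, $\|(L')^{-1}\|\to0$. A plane which is the graph of a matrix $Z:\R^u\to\R^{d-u}$ is mapped to the graph of $L''Z(L')^{-1}$. As $n\to\infty$, this linear transformation of $Z$ has a limit. The limit is zero if $O_l$ has no focus at $u$. Otherwise it keeps only the entry of $Z$ that takes $v_u$ to $v_{u+1}$.

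Start with the tangent plane to $W^u_{loc}(P)$ at $M_p^-$. Apply $A_0$, then the limit transformation at $O_0$, then $A_1$, and so on. For generic $A_l$, the plane that arrives at each $M_l^+$ is a graph over $\R^u$, so the process can be continued. The last limit transformation, at $P$, is zero.

Now fix a small $\beta>0$. Take any graph of slope at most $\beta$ over a $\beta$-ball in $\R^u$, centred at the point of $S_\nu$ near $M_p^-$, and carry it around the cycle. Near each $M_l^-$ keep only the part that lies over the $\beta$-ball centred at the point of $S_\nu$. For large $n$, its tangent planes stay close to the planes constructed above, and $L'$ is strongly expanding. So near all the points $M_l^\pm$ we get graphs of bounded slope over balls of radii independent of $n$. The last graph again has slope at most $\beta$ over the whole $\beta$-ball, and the inverse return map contracts it by a factor that tends to zero.

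Repeat this procedure, and take a uniform limit of a subsequence of the graphs. The backward orbits of its points stay $O(\beta)$-close to $S_\nu$ and converge to $S_\nu$ exponentially, so the limit lies in $W^+(S_\nu)$. Its image near $M_p^+$ is a graph over a ball of fixed radius whose centre tends to zero as $n\to\infty$. This is the required disc.

The second statement follows by the same argument for the inverse map and the last $s$ coordinates, since no parameter is attached to a focus at $u+k$.
\end{proof}

Choose a point on each fragile orbit not used so far, and take the neighbourhoods $V$ away from these points. Fix a large $n$ and restore these fragile orbits by gluing at the chosen points. Denote the resulting $C^\infty$ map by $g$. It is as close to $f$ as we wish.

\begin{lem}\label{lem:connect}
If there are two blocks, then, after an arbitrarily small perturbation of $g$ away from $S_1$ and $S_2$, there are non-periodic orbits in $U$ of the following kinds:
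\begin{itemize}
\item[(a)] a \emph{loop} in $W^+(S_\nu)\cap W^-(S_\nu)$, for $\nu=1,2$;
\item[(b)] a \emph{link} in $W^+(S_1)\cap W^-(S_2)$;
\item[(c)] orbits in $W^u(P)\cap W^-(S_1)$ and $W^+(S_1)\cap W^s(P)$;
\item[(d)] orbits in $W^u(Q)\cap W^-(S_2)$ and $W^+(S_2)\cap W^s(Q)$.
\end{itemize}
If there is one block, we obtain the loop of $S_1$, the orbits (c), and a link in $W^+(S_1)\cap W^s(Q)$.
\end{lem}

\begin{proof}
The discs of Lemma \ref{lem:discs} give the orbits from $S_1$ to $P$ and from $Q$ to $S_2$. The forward iterates of the disc near $M_p^+$ accumulate on all of $W^u_{loc}(P)$. So each chosen point $z$ is a limit of points of $W^+(S_\nu)$ whose backward orbits follow that of $z$ and then stay in $V$. Similarly, $z$ is a limit of points of $W^-(S_\nu)$ whose forward orbits follow that of $z$ and then stay in $V$. The point $z$ itself lies in $W^u(P)\cap W^s(Q)$.

Hence a gluing at $z$ connects any one of $W^+(S_1)$, $W^+(S_2)$, $W^u(P)$ to any one of $W^-(S_1)$, $W^-(S_2)$, $W^s(Q)$. Gluings on different fragile orbits do not interfere. We need five of them with two blocks, and three with one block.
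\end{proof}

\section{Blenders near the neutral orbits}\label{sec:blenders}

We describe the construction for $g$ and $S=S_1$. For $S_2$ it is applied to $g^{-1}$, and the resulting objects are marked by primes.

Takens' theorem \cite{Ta} concerns a fixed point of a $C^\infty$ diffeomorphism whose multipliers $\mu_i$ off the unit circle satisfy $\prod|\mu_i|^{m_i}\notin\{1,|\mu_j|\}$ for all $j$ and all integers $m_i\geq0$ with $\sum m_i\geq2$. It gives local coordinates of any prescribed finite smoothness in which the map has the form
\[
T_0(x^+,x^0,x^-)=\big(C^+(x^0)x^+,\ h(x^0),\ C^-(x^0)x^-\big).
\]
Here $x^+,x^0,x^-$ correspond to the multipliers outside, on and inside the unit circle. We use such $C^{r+2}$ coordinates for the period map at a point of $S$. The matrix $J=Dh(0)$ satisfies $J^{2a}=I$. Choose Euclidean norms for which $J$ is orthogonal and $(C^+)^{-1}$ and $C^-$ are uniform contractions. On products we use the maximum norm.

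The loop passes through points $(z^+,0,0)$ and $(0,0,z^-)$. Let $T_1:x\mapsto\bar x$ be the transition between their neighbourhoods. The link passes through a point $(w,0,0)$, and through a point $(w',0,0)$ in the Takens coordinates $(y^+,y^0,y^-)$ of $g^{-1}$ at $S_2$. Let $T_*$ be the corresponding transition. With one block, $(y^+,y^-)$ are coordinates near $Q$ with $W^s_{loc}(Q)=\{y^-=0\}$, and $y^0$ is absent.

By changing the derivative at one point of each orbit from Lemma \ref{lem:connect}, we achieve the following generic properties.
\begin{itemize}
\item The map $T_1$ can be written in the cross form
\begin{equation}\label{eq:T1}
(x^+-z^+,\ \bar x^0,\ \bar x^--z^-)=\Theta(\bar x^+,x^0,x^-),\qquad\Theta(0)=0,
\end{equation}
and the block $B=\partial\bar x^0/\partial x^0$ of $D\Theta(0)$ is invertible and has simple eigenvalues.
\item The surface $T_*\{x^-=0\}$ is transverse to $\{y^-=0\}$. These surfaces have complementary dimensions.
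\item Along the orbits (c), $W^u(P)$ is transverse to $\{x^+=0\}$ and $W^+(S)$ is transverse to $W^s(P)$. The corresponding property holds for the orbits (d).
\end{itemize}
Since $B$ has simple non-zero eigenvalues, there is a unit vector $b$ such that $Bb,\dots,B^ab$ is a basis of $\R^a$.

For a large integer $N$ put
\[
\rho=e^{-1/N},\qquad\delta=N^{-2}.
\]
We define a map $g_N$ by three perturbations, each of which tends to zero in $C^r$ as $N\to\infty$.

First, replace $h$ by $\rho h$ near $S$, by multiplying $x^0$ by a cut-off version of the constant $\rho$. The orbits from Lemma \ref{lem:connect} meet a small neighbourhood of $S$ only in $\{x^0=0\}$, so they do not move. We take $z^\pm$ and $w$ in the region where the cut-off is complete. The map $\Theta$ now depends on $N$, but it converges in $C^1$ and still vanishes at zero.

Second, compose $T_1$ with the translation by $(0,\delta b,0)$, by a gluing at $(0,0,z^-)$. The third perturbation is a gluing on the link, which is specified in Lemma \ref{lem:link}. Neither gluing affects the orbits (c) and (d).

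Near $(0,0,z^-)$ we introduce the coordinates
\[
x^+=\delta^2X^+,\qquad x^0=\delta X^0,\qquad x^-=z^-+\delta^{1/2}X^-.
\]
In the rest of this section, $o(1)$ stands for a function that tends to zero in $C^1$ on every bounded set as $N\to\infty$.

\begin{lem}\label{lem:rescale}
Fix $t\in(0,1)$, and let $n$ be a multiple of $2a$ nearest to $N\ln(1/t)$. The map $T_1\circ T_0^n:X\mapsto\bar X$ has the cross form
\begin{equation}\label{eq:cross}
X^+=o(1),\qquad\bar X^0=\varphi_t(X^0)+o(1),\qquad\bar X^-=o(1),
\end{equation}
where $\varphi_t(x)=b+tBx$ and the $o(1)$ terms are functions of $(\bar X^+,X^0,X^-)$.
\end{lem}

\begin{proof}
If $x^0=O(\delta)$, then $Dh(x^0)=J+O(\delta)$. Since $n\delta\to0$, the first $n$ iterates of $x^0$ remain $O(\delta)$, and the derivative of $(\rho h)^n$ is $\rho^n(I+O(n\delta))$, which tends to $tI$. Let $x_n=T_0^n(x)$. For some $\theta<1$ we obtain
\begin{equation}\label{eq:local}
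x^+=O(\theta^N),\qquad x_n^0=\delta\,(tX^0+o(1)),\qquad x_n^-=O(\theta^N).
\end{equation}
These are $C^1$ estimates for functions of $(x_n^+,X^0,X^-)$, and only the first function depends on $x_n^+$.

Substitute $x_n^0$, $x_n^-$ and $\bar x^+=\delta^2\bar X^+$ into \eqref{eq:T1}, and add the translation. This gives
\[
x_n^+=z^++O(\delta),\qquad\bar x^0=\delta\,(b+tBX^0+o(1)),\qquad\bar x^-=z^-+O(\delta),
\]
again in $C^1$. Together with the first formula in \eqref{eq:local}, this is \eqref{eq:cross}.
\end{proof}

Fix $t_0\in(0,1)$ with $t_0\|B\|\leq1/2$. For a ball $D$, we denote by $\frac12D$ the concentric ball of half the radius.

\begin{lem}\label{lem:cover}
There are a closed ball $D\subset\{|x|\leq3\}\subset\R^a$, with centre $x_*$, and finitely many maps $W_i$, each a composition of $a+1$ maps $\varphi_t$ with $t\in(0,t_0)$, such that $D\subset\bigcup_iW_i(\frac12D)$.
\end{lem}

\begin{proof}
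For $\mathbf t=(t_1,\dots,t_a)\in(0,t_0)^a$, let $W_{\mathbf t}=\varphi_{t_1}\circ\dots\circ\varphi_{t_a}\circ\varphi_{t'}$. Then
\[
W_{\mathbf t}(x)=b+\sum_{l=1}^at_1\cdots t_l\,B^lb+t't_1\cdots t_a\,B^{a+1}x.
\]
By the choice of $b$, at $t'=0$ the right-hand side, as a function of $\mathbf t$, is a diffeomorphism onto an open subset of $\{|x|\leq2\}$. Take $x_*$ in this subset. For a fixed small $t'>0$, the image of $\mathbf t\mapsto W_{\mathbf t}(x_*)$ contains a small closed ball $D$ centred at $x_*$. The open sets $W_{\mathbf t}(\mathrm{int}\,\frac12D)$ then cover $D$, and we take a finite subcover.
\end{proof}

Only finitely many values of $t$ occur in the $W_i$, and for large $N$ they have distinct return times $n$. For these values, the right-hand sides of \eqref{eq:cross} are contractions of the box
\[
\Delta=\{|X^+|\leq1,\ |X^0|\leq4,\ |X^-|\leq1\}
\]
into its interior. This is the standard setting of a horseshoe. Each two-sided sequence of these values of $t$ is the itinerary of exactly one orbit whose returns lie in $\Delta$, and these orbits form a basic set $\Lambda\subset U$ of index $u$. Its local unstable manifolds are graphs of small slope over $X^+$, and its local stable manifolds are graphs of small slope over $(X^0,X^-)$. A point whose whole past consists of such returns lies in $W^u(\Lambda)$.

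\begin{lem}\label{lem:related}
For large $N$, the set $\Lambda$ is homoclinically related to $P$ by orbits in $U$.
\end{lem}

\begin{proof}
For $g_N$, the orbit $S$ is hyperbolic of index $u$, and it is related to $P$ by the orbits (c). Since $\rho(1+O(\delta))<1$, the manifold $W^s(S)$ contains $\Delta\cap\{X^+=0\}$, which crosses the local unstable manifolds of $\Lambda$ transversely. Setting $x^0=0$ and $x^-=0$ in \eqref{eq:T1} shows that $W^u(S)$ contains a graph $(X^0,X^-)=(b,0)+o(1)$ over $\{|X^+|\leq1\}$. This graph crosses the local stable manifolds of $\Lambda$ transversely.
\end{proof}

Write $\xi=(X^+,X^0)$ and $\eta=X^-$. Compose the $a+1$ maps \eqref{eq:cross} that correspond to $W_i$, and solve the central equation for $X^0$. By the implicit function theorem, the composition takes $(\xi,\eta)$ to $(\bar\xi,\bar\eta)$ whenever
\begin{equation}\label{eq:word}
\xi=\big(0,W_i^{-1}(\bar X^0)\big)+\phi_i(\bar\xi,\eta),\qquad\bar\eta=\psi_i(\bar\xi,\eta),
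\end{equation}
where $\phi_i,\psi_i=o(1)$. We use these functions on the domain $|\bar X^+|\leq1$, $\bar X^0\in D$, $|\eta|\leq1$. If the resulting $X^0$ belongs to $D$, then all the intermediate returns lie in $\Delta$.

\begin{lem}\label{lem:link}
The gluing on the link can be chosen such that an iterate of $g_N$ takes $(\xi,\eta)$ to $(\xi',\eta')$ whenever $|\eta|,|\eta'|\leq1$ and
\begin{equation}\label{eq:link}
\xi=(0,x_*)+\phi(\eta,\eta'),\qquad\xi'=(0,x_*')+\phi'(\eta,\eta'),
\end{equation}
where $\phi,\phi'=o(1)$. With one block, $W^s(Q)$ contains a disc $\xi=(0,x_*)+\phi(\eta)$, $|\eta|\leq1$, where $\phi=o(1)$.
\end{lem}

\begin{proof}
Use the passage $T_0^n$ that corresponds to $t=1/2$, now ending near $(w,0,0)$. Put $c=(\rho h)^n(\delta x_*)$, and define $c'$ in the same way at $S_2$. A gluing of size $O(\delta)$ makes $T_*(w,c,0)=(w',c',0)$.

By transversality, on the graph of $T_*$ the variables $(x^+,x^0,y^+,y^0)$ are functions of $(x^-,y^-)$ with uniformly bounded derivatives. At zero they equal $(w,c,w',c')$. Substitute \eqref{eq:local} on both sides of the link. The arguments $x^-_n,y^-_n$ are exponentially small in $C^1$. So the central equations, divided by $\delta$, read
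\[
\tfrac12(X^0-x_*)=o(1),\qquad\tfrac12(X'^{\,0}-x_*')=o(1).
\]
We solve them for $X^0$ and $X'^{\,0}$. The first formula in \eqref{eq:local} then gives $X^+,X'^{\,+}=o(1)$. With one block, we put $y^-=0$ and argue in the same way.
\end{proof}

\begin{lem}\label{lem:robust}
Let $N$ be large. For every map sufficiently $C^1$-close to $g_N$, we have $W^u(\Lambda)\cap W^s(\Lambda')\neq\emptyset$ if there are two blocks, and $W^u(\Lambda)\cap W^s(Q)\neq\emptyset$ if there is one. Moreover, $\Lambda$ is a cs-blender with jump $a$, and $\Lambda'$ is a cu-blender with jump $k-a$.
\end{lem}

\begin{proof}
Let $L\geq1$ be a Lipschitz constant of all $W_i^{-1}$ and $(W_i')^{-1}$. Choose $\kappa\in(0,1/(16L))$ such that $(2L+4)\kappa$ is smaller than the radii of $\frac12D$ and $\frac12D'$. Fix $N$ so large that the remainders in \eqref{eq:word}, in its primed version and in \eqref{eq:link} have sizes and Lipschitz constants less than $\kappa$. These are finitely many cross forms on compact domains, so they persist, with the same bounds, for all $C^1$-close maps. Extend the remainders to all values of their arguments by composing them with the nearest-point projections onto the balls that form their domains. The bounds are preserved.

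Given words $i_1,\dots,i_q$ and $i_1',\dots,i_q'$, consider the following system for $\zeta_l=(\xi_l,\eta_l,\xi_l',\eta_l')$, $l=0,\dots,q$. The vector $\zeta_0$ satisfies \eqref{eq:link}. For $l=1,\dots,q$,
\[
\xi_l=\big(0,W_{i_l}^{-1}(X^0_{l-1})\big)+\phi_{i_l}(\xi_{l-1},\eta_l),\qquad\eta_{l-1}=\psi_{i_l}(\xi_{l-1},\eta_l),
\]
and the same equations hold with primes. Finally, $\eta_q=0$ and $\eta_q'=0$. In the norm $\max_l(4L)^{-l}|\zeta_l|$, the right-hand side has Lipschitz constant at most $\max(\frac14+\kappa,\,4L\kappa)\leq\frac12$. So there is a unique solution $\zeta^{(q)}$.

Extend both words by one arbitrary letter. The first $q+1$ terms of $\zeta^{(q+1)}$ solve the previous system with the values of $\eta_q$ and $\eta_q'$ changed by at most $\kappa$. Hence
\begin{equation}\label{eq:drift}
|\zeta_l^{(q+1)}-\zeta_l^{(q)}|\leq2\kappa\,(4L)^{l-q}\qquad(l\leq q).
\end{equation}
Thus, whatever letters are added, $\zeta_l^{(q)}$ converges as $q\to\infty$ and stays within $3\kappa$ of $\zeta_l^{(l)}$.

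We choose the letters inductively, so that the component $X_q^0$ of $\zeta^{(q)}$ is within $(2L+1)\kappa$ of $\frac12D$. This holds for $q=0$ by \eqref{eq:link}. If it holds for $q$, then $X_q^0\in D$, and Lemma \ref{lem:cover} gives $i_{q+1}$ with $W_{i_{q+1}}^{-1}(X_q^0)\in\frac12D$. In passing to $\zeta^{(q+1)}$, the component $X_q^0$ moves by at most $2\kappa$, by \eqref{eq:drift}. So the property holds for $q+1$. The letter $i_{q+1}'$ is chosen in the same way.

In the limit, all $X_l^0$ are within $(2L+4)\kappa$ of $\frac12D$, hence in $D$, and $|X_l^+|,|\eta_l|\leq\kappa$. The same holds with primes. So all the arguments lie in the original domains, and the limit is a true orbit. The point $(\xi_0,\eta_0)$ belongs to $W^u(\Lambda)$, and its image $(\xi_0',\eta_0')$ belongs to $W^s(\Lambda')$.

With the primed variables omitted, the same argument shows that $W^u(\Lambda)$ meets every disc $\xi=(0,x_*)+\phi(\eta)$, $|\eta|\leq1$, with $\|\phi\|_{C^1}<\kappa$. These discs have dimension $d-u-a$. This proves the blender property of $\Lambda$ and, by Lemma \ref{lem:link}, the statement for one block. The argument for $\Lambda'$ is symmetric.
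\end{proof}

\section{A dimension estimate}\label{sec:dim}

For an injective linear map $A$, let $m(A)=\min_{|v|=1}|Av|$.

\begin{lem}\label{lem:dim}
Let a compact invariant set $K$ of $f\in\Diff^1(M)$ be dominated at $j_1$ and at $j_2>j_1$. Suppose that, for some $q\geq1$ and $\gamma\in(0,1)$, both splittings $E\oplus E'$ satisfy $\|Df^q|_{E'}\|<\gamma\,m(Df^q|_E)$ on $K$, and
\[
h_{top}(f^q|_K)<\tfrac12|\ln\gamma|.
\]
Then $K$ has a neighbourhood $U$ such that no $C^r$-diffeomorphism sufficiently $C^1$-close to $f$ has a $C^r$-robust cycle between basic sets $\Lambda_1,\Lambda_2\subset U$ with $\mathrm{ind}\,\Lambda_1<j_1$ and $\mathrm{ind}\,\Lambda_2>j_2$.
\end{lem}

\begin{proof}
For small $U$ and $g$ close to $f$, the splittings and the inequalities for them persist on the maximal invariant set $K_g$ of the closure of $U$. Put $G=g^q$, and let $E\oplus E'$ be the splitting at $j_1$. We first estimate the upper box dimension of the local unstable set $W^u_\delta(\Lambda_1)$.

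Suppose that the backward $G$-orbits of $x$ and $y$ stay $2\delta$-close to that of $z\in\Lambda_1$ for $n$ steps. Write the difference of $G^{-l}x$ and $G^{-l}y$ in the exponential chart at $G^{-l}z$ as $v_l+v_l'\in E\oplus E'$. Consecutive differences are related by linear maps close to $DG(G^{-l}z)$. Fix $\delta$ small, uniformly for all $g$ near $f$, so that the cone $|v|>|v'|$ is forward invariant under these maps and
\[
|v_{l-1}'|\leq\gamma\,m\big(DG|_{E(G^{-l}z)}\big)\,|v_l'|\qquad\text{whenever }|v_l|\leq|v_l'|.
\]
If $|v_0|\leq|v_0'|$, then this inequality applies for all $l\leq n$, and so $|v_0'|\leq\gamma^n\,m(DG^n|_{E(G^{-n}z)})\,|v_n'|$. Since $\dim E>\mathrm{ind}\,\Lambda_1$, each fibre of $E$ over $\Lambda_1$ contains a non-zero stable vector. Hence $m(DG^n|_E)$ is bounded on $\Lambda_1$. In all cases we obtain
\begin{equation}\label{eq:thin}
|v_0'|\leq\max(|v_0|,\ C\gamma^n).
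\end{equation}

Take $\chi$ with $h_{top}(f^q|_K)<\chi<\frac12|\ln\gamma|$. Cover $K$ by finitely many open sets of diameter less than $\delta$. For some $n_0$, the orbit segments of $f^q|_K$ of length $n_0$ are described by at most $e^{\chi n_0}$ itineraries through these sets. By compactness, the same itineraries serve for $G|_{K_g}$ if $U$ is small and $g$ is close to $f$. Concatenating them, we find $O(e^{\chi n})$ points $z\in\Lambda_1$ such that every point of $W^u_\delta(\Lambda_1)$ stays $2\delta$-close to one of them for $n$ backward steps.

By \eqref{eq:thin}, the points that follow a given $z$ are covered by $O(\gamma^{-nj_1})$ balls of radius $O(\gamma^n)$. The same argument applies to $g^{-1}$ and $j_2$. Therefore
\begin{equation}\label{eq:dims}
\overline{\dim}_B W^u_\delta(\Lambda_1)+\overline{\dim}_B W^s_\delta(\Lambda_2)\leq j_1+(d-j_2)+\frac{2\chi}{|\ln\gamma|}<d.
\end{equation}

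Now take small compact isolating neighbourhoods $U_1,U_2\subset U$ of $\Lambda_1,\Lambda_2$ such that $U_1\cup g(U_1)$ is disjoint from $U_2$, and let $g$ vary in a small $C^r$-neighbourhood. The compact sets $Y_1=\bigcap_{l\geq0}g^l(U_1)$ and $Y_2=\bigcap_{l\geq0}g^{-l}(U_2)$ lie in $W^u_\delta(\Lambda_1)$ and $W^s_\delta(\Lambda_2)$, and they depend only on the restriction of $g$ to $U_1\cup U_2$. For each $n$, the condition $g^n(Y_1)\cap Y_2=\emptyset$ is open. By Baire's theorem, it remains to prove that it is dense.

If $x\in Y_1$ and $g^n(x)\in Y_2$, then the orbit of $x$ is not periodic, and at some intermediate time it lies outside $U_1\cup U_2$. Translations near this point move $g^n(x)$ in all directions. By compactness, there is a finite-parameter family $g_t$, with $g_0=g$ and $g_t=g$ on $U_1\cup U_2$, such that $t\mapsto g_t^n(x)$ is a submersion for small $t$ and all $x$ near $Y_1\cap g^{-n}(Y_2)$. For small $t$, other points of $Y_1$ cannot give an intersection.

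Cover $Y_1$ and $Y_2$ by balls of radius $\beta$. For each pair of balls, the set of small $t$ for which $g_t^n$ sends a point of the first ball into the second has measure $O(\beta^d)$. By \eqref{eq:dims}, the number of pairs can be taken $o(\beta^{-d})$. Hence $g_t^n(Y_1)\cap Y_2=\emptyset$ for almost all small $t$.
\end{proof}

\section{Proofs of Theorems \ref{thm1}--\ref{thm4}}\label{sec:proofs}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

Take the map $g_N$ from Section \ref{sec:blenders} with $N$ large. By Lemma \ref{lem:related}, the horseshoe $\Lambda$ and the saddle $P$ are joined in both directions by transverse orbits in $U$. So they are contained in one basic set $\Lambda_1\subset U$. In the same way, $\Lambda'$ and $Q$ are contained in a basic set $\Lambda_2\subset U$. With one block, we take the orbit of $Q$ for $\Lambda_2$.

By Lemma \ref{lem:robust}, $W^u(\Lambda_1)$ meets $W^s(\Lambda_2)$ robustly, and the two sets contain the required blenders. The transverse orbits $\Gamma_l$ survive all our perturbations, so $W^u(Q)$ meets $W^s(P)$ transversely by the inclination lemma. Smoothing $g_N$ inside $U$ completes the proof of Theorem \ref{thm1}.

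For Theorem \ref{thm2}, note that all invariant measures on $\C$ are supported on the saddles, so $h_{top}(f|_\C)=0$. By (C2), Lemma \ref{lem:dim} applies to $K=\C$ and two gaps $j_1<j_2$, with $\gamma=1/2$ and $q$ large. \qed

\subsection{Proof of Theorem \ref{thm3}}

We use two results of Bonatti, Crovisier, D\'iaz and Gourmelon, restated in terms of unstable indices.
\begin{itemize}
\item[(i)] \cite[Corollary 2.4]{BCDG}, based on \cite{BDK}. For $C^1$-generic $f$, if $P$ and $Q$ have indices $u$ and $u+k$ and lie in one homoclinic class, then there are transitive hyperbolic sets $K_0\ni P,\,K_1,\dots,K_k\ni Q$ of indices $u,\dots,u+k$ such that consecutive sets form robust cycles.
\item[(ii)] \cite[Theorem 5]{BCDG}. If the homoclinic class of $P$ is non-trivial and is not dominated at $j\neq u$, then an arbitrarily $C^1$-small perturbation creates a saddle, homoclinically related to $P$, which has a focus at $j$ and no other multiplier of the same modulus.
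\end{itemize}
The case $k=1$ is (i), so let $k\geq2$. For given continuations of $P$ and $Q$, the conclusion of (ii) and the conclusion of the theorem are open properties. Countably many local continuations cover all saddles of all diffeomorphisms, and the boundary of an open set is nowhere dense. So a generic $f$ has each of these properties as soon as it is approximated by maps that have it. Generically, all periodic orbits also satisfy (C1).

Thus $f$ itself has saddles $O_1,\dots,O_p=P$, on distinct and homoclinically related orbits, such that for all $j\in(u,u+k)$ except at most one, one of them has a focus at $j$. It suffices to approximate $f$ by maps to which Theorem \ref{thm1} applies.

Suppose that a map close to $f$ has a given finite set of orbits connecting $P$ and $Q$. We show how to add one more. Choose $z_i\in W^u(K_{i-1})\cap W^s(K_i)$ for $i=1,\dots,k$. The sets $K_i$ are disjoint and $k\geq2$, so these points lie on distinct orbits, none of which is among the given ones. Take small balls around the $z_i$ which avoid the sets $K_i$, the given orbits, and all other points of the orbits of $z_1,\dots,z_k$.

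By transitivity of the $K_i$ and shadowing, there are a half-orbit in $W^u(P)$ that ends near $z_1$, orbit segments that lead from near $z_i$ to near $z_{i+1}$, and a half-orbit in $W^s(Q)$ that starts near $z_k$. Their ends are as close to the $z_i$ as we wish, and their other points avoid the balls. Gluing at $z_1,\dots,z_k$ gives a new orbit from $P$ to $Q$. Orbits from $Q$ to $P$ are created in the same way.

Since the cycles in (i) are robust, we can repeat this step. We obtain seven fragile orbits and one orbit from $Q$ to $P$, which we make transverse. The homoclinic relations and the inclination lemma then give the orbits $\Gamma_1,\dots,\Gamma_p$. The resulting cycle satisfies (C1) and has at most one gap. \qed

\subsection{Proof of Theorem \ref{thm4}}

Define $\Psi^1:\R^k\to\R^k$ by
\[
\Psi^1_j(x)=\frac{5^j\arctan x_j}{\prod_{l>j}(1+x_l^2)}\qquad(j=1,\dots,k),
\]
and put $\Psi^0=5^{-k-1}\Psi^1$. Both maps are orientation-preserving embeddings with bounded image, and both fix $0$. Their derivatives are upper triangular, and each diagonal entry is at most $1/5$ of the next one. Also, $|\Psi^0(x)|\leq|x|/5$.

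Take closed balls $D_1\subset\mathrm{int}\,D_2$ centred at $0$ such that the closures of both images lie in $\mathrm{int}\,D_1$. By the disc theorem, there is a smooth path $h_t$, $t\in[0,1]$, of diffeomorphisms of $\R^k$ supported in a larger concentric ball $D_3$, such that $h_0=\Psi^0$ and $h_1=\Psi^1$ on $D_2$. Let $R$ be a radial diffeomorphism which is the identity on $D_1$, maps $D_3$ onto $D_2$, and is linear outside $D_3$. The maps $\Phi_t=h_t\circ R$ extend to $\mathbb S^k=\R^k\cup\{\infty\}$, with a hyperbolic source at $\infty$. For $t=0,1$ we have $\Phi_t=\Psi^t$ on $D_1$, and any sequence of these two maps eventually brings every point of $\R^k$ into $\mathrm{int}\,D_1$.

Let $H$ be Smale's horseshoe map of $\mathbb S^2$, whose chain-recurrent set consists of a sink, a source and an affine horseshoe $\Sigma$ on the symbols $0,1$. Choose the expansion rate on $\Sigma$ at least $5$ times larger, and the contraction rate at least $5$ times smaller, than all diagonal entries of $D\Psi^0$ and $D\Psi^1$ on $D_1$. Let $t:\mathbb S^2\to[0,1]$ be smooth, equal to $1$ near the points of $\Sigma$ with current symbol $1$, and equal to $0$ near the rest of the chain-recurrent set. Put
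\[
f(y,x)=\big(H(y),\Phi_{t(y)}(x)\big).
\]
The invariant set $\Sigma\times\{0\}$ contains fixed points $P$ and $Q$ of indices $1$ and $k+1$. Any two of its periodic orbits are joined by infinitely many heteroclinic orbits in each direction.

The chain-recurrent set of $f$ is contained in the disjoint union of four hyperbolic fixed points, the hyperbolic set $\Sigma\times\{\infty\}$, and the maximal invariant set $K$ of $\Sigma\times D_1$. A constant diagonal change of the fibre metric makes the off-diagonal entries of $Df$ on $K$ as small as we wish. Hence $K$ is dominated at every $j=1,\dots,k+1$, and the inequality of Lemma \ref{lem:dim} for the splittings holds with $q=1$ and $\gamma=2/9$.

Forgetting the coordinates $x_1,\dots,x_k$ one after another presents $f|_K$ as a tower of extensions of $H|_\Sigma$ by monotone maps of compact subsets of the line. The fibre entropy of such an extension is zero. The entropy of an extension is at most the entropy of the factor plus the supremum of the fibre entropies \cite{Bo}. So
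\[
h_{top}(f|_K)\leq\ln2<\tfrac12\ln\tfrac92 .
\]

A heterodimensional cycle of a map $C^1$-close to $f$ is chain-transitive, so it lies near one of the listed sets. It cannot lie near a hyperbolic one, so it lies near $K$. If its co-index is at least three, there are two integers strictly between its indices, and Lemma \ref{lem:dim} shows that it is not robust. This gives the neighbourhood $\mathcal U$.

A periodic orbit in $\Sigma\times\{0\}$ on which the symbol $0$ has frequency $\omega$ has the fibre exponents $(j-(k+1)\omega)\ln5$, $j=1,\dots,k$. So for each $i=1,\dots,k-1$ there are two distinct saddle orbits $R_i,R_i'$ of index $i+1$ in this set. They are homoclinically related, since $K$ is dominated at $i+1$. Put $R_0'=P$ and $R_k=Q$.

For $i=1,\dots,k$, choose a cycle of co-index one between $R_{i-1}'$ and $R_i$ with four fragile orbits. These cycles are pairwise disjoint and satisfy (C1). Apply Theorem \ref{thm1} to them one after another, in disjoint neighbourhoods. We obtain an open subset of $\mathcal U$ where $P$ and $Q$ lie in the same chain-recurrence class. For $C^1$-generic maps, the chain-recurrence class of a saddle equals its homoclinic class \cite{BC}. \qed

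\end{document}
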